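\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\VV}{\mathbb V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\hm}{\widehat{\mathfrak m}}
\newcommand{\hn}{\widehat{\mathfrak n}}
\newcommand{\hG}{\widehat G}
\newcommand{\hM}{\widehat M}
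\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\W}{\mathrm W}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\begin{document}

\title{Formal Degrees and Parabolic Induction: the General Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the formal degree conjecture is compatible with parabolic induction for all reductive $p$-adic groups, all parabolic subgroups and all discrete series. We assume the refined local Langlands correspondence and Langlands' formula for the Plancherel measures of generic supercuspidal representations. The main step needs no correspondence for the ambient group: it expresses formal degrees, weighted by multiplicities in Jacquet modules, through Euler characteristics on the dual side. As an application, we prove the formal degree formula unconditionally, for every $p$, for the discrete series of split groups supported on Levi subgroups of type $\mathrm A$.
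\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\QQ_p$, let $G$ be a connected reductive group over $F$, and let $A_G$ be the maximal split torus of its center. The formal degree $d(\pi)$ of a discrete series $\pi$ of $G$ is defined by
\[
\int_{G/A_G}|(\pi(g)v,v)|^2\,dg=d(\pi)^{-1}\qquad(\|v\|=1).
\]
Hiraga, Ichino and Ikeda \cite{HII} conjectured that, for the measure recalled in \S\ref{s:measures},
\begin{equation}\label{eq:HII}
d(\pi)=\dim\rho_\pi\cdot d(\varphi_\pi),\qquad\text{where}\quad
d(\varphi):=\frac{|\gamma(0,\Ad\circ\varphi,\psi)|}{|S^\natural_\varphi|}.
\end{equation}
Here $(\varphi_\pi,\rho_\pi)$ is the refined Langlands parameter of $\pi$, and $S_\varphi^\natural$ is the centralizer of $\varphi$ in the dual group of $G/A_G$.

The representation $\pi$ is a subquotient of some $i_P^G\sigma_\lambda$, where $P=MN$ is a parabolic subgroup, $\sigma$ is a unitary supercuspidal representation of $M$, and $\lambda$ is real. The conjecture predicts
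\begin{equation}\label{eq:quotient}
\frac{d(\pi)}{d(\sigma)}=\frac{\dim\rho_\pi}{\dim\rho_\sigma}\cdot
\frac{|S^\natural_{\varphi_\sigma}|}{|S^\natural_{\varphi_\pi}|}\cdot
\frac{|\gamma(0,\Ad\circ\varphi_\pi,\psi)|}{|\gamma(0,\Ad\circ\varphi_\sigma,\psi)|}.
\end{equation}
Wang \cite{Wang} studied \eqref{eq:quotient} for $G$ unramified, $P$ maximal and $\pi$ generic. Under the refined local Langlands correspondence (LLC) and some working hypotheses, the main theorem of \cite{Wang} reduces that case to an identity between the orders of the two centralizers. The identity is checked there for $\mathrm G_2$ and for an example in $\GL_{2n}$.

We remove the three restrictions and prove the identity.

\begin{introthm}[Theorem \ref{t:main}]\label{A}
Assume the refined LLC, its compatibility with supercuspidal supports, and Langlands' formula for the Plancherel measures of generic supercuspidal representations, as stated in \S\ref{ss:main}. Then \eqref{eq:quotient} holds for every connected reductive $G$, every $P$ and every discrete series $\pi$. Moreover, \eqref{eq:HII} for $G$ follows from \eqref{eq:HII} for the generic supercuspidal representations of the Levi subgroups of its quasi-split inner form.
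\end{introthm}

These are the hypotheses of \cite{Wang}, stated for all Levi subgroups and for inner forms. We do not need the further assumption made there that generic supercuspidal parameters are trivial on $\SL_2(\CC)$.

In higher rank several discrete series can share a supercuspidal support, and the $\mu$-function has a singularity along many hyperplanes at once. The next theorem handles both difficulties, and assumes nothing about the LLC for $G$. In \S\ref{ss:construction} we attach to $\varphi_\sigma$ and $\lambda$ at most one discrete parameter $\varphi_\lambda$ of $G$, together with a variety $\cP_\lambda$ which is a graded analogue of a Springer fiber.

\begin{introthm}[Theorem \ref{t:euler}]\label{B}
Let $G$, $P$ and $\sigma$ be arbitrary. Suppose that the Plancherel measure of $\sigma$ is given by Langlands' formula for a discrete parameter $\varphi_\sigma$ of $M$. Then
\[
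\sum_{\pi\ \mathrm{discrete}}[r_P\pi:\sigma_\lambda]\,\frac{d(\pi)}{d(\sigma)}
=|\chi(\cP_\lambda)|\cdot\frac{d(\varphi_\lambda)}{d(\varphi_\sigma)},
\]
where $\chi$ is the Euler characteristic. If there is no discrete $\varphi_\lambda$, the sum is zero.
\end{introthm}

As an application we obtain an unconditional result.

\begin{introthm}[Theorem \ref{t:typeA}]\label{C}
Let $G$ be split and let $p$ be arbitrary. Then \eqref{eq:HII} holds for every discrete series supported on a Levi subgroup whose simple factors are all of type $\mathrm A$. Here $\varphi_\pi$ is the discrete parameter whose semisimplification is the Fargues--Scholze parameter of $\pi$, and $\rho_\pi$ is given by the construction of Lusztig and Aubert--Moussaoui--Solleveld.
\end{introthm}

This covers all non-supercuspidal discrete series of $\mathrm G_2$. In $\mathrm E_8$ it covers the maximal Levi subgroups of types $\mathrm A_7$, $\mathrm A_6\times\mathrm A_1$, $\mathrm A_4\times\mathrm A_3$, $\mathrm A_4\times\mathrm A_2\times\mathrm A_1$ and all their Levi subgroups, with no tameness condition on $\sigma$. We do not prove \eqref{eq:HII} for generic supercuspidal representations in general, nor character identities for the packets in Theorem \ref{C}.

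The quotient $d(\pi)/d(\sigma)$ was related to residues of the $\mu$-function by Heiermann \cite{H2}, and computed for $\GL_n$ by Aubert and Plymen \cite{AP}. The conjecture is known for unipotent representations \cite{Re,FOS} and for classical groups \cite{ILM,BP}. Ricci \cite{Ri} treats the principal series of quasi-split groups, and Takanashi \cite{Tak} treats $\mathrm G_2$.

We prove Theorem \ref{B} by evaluating one contour integral of the $\mu$-function in two ways. By Heiermann's Paley--Wiener theorem, it is the Plancherel average of the exponents of Jacquet modules; for affine Hecke algebras this formula is due to Opdam \cite{Op}. On the dual side, it is a multiplicity in an equivariant $D$-module. The idea of replacing iterated residues by the geometry of nilpotent orbits appears in the work of Kazhdan and Okounkov \cite{KO} on Eisenstein series. The removal of unstable orbits by a large twist is familiar from geometric invariant theory \cite{Te}.

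Notation and measures are fixed in \S\S\ref{s:prelim}--\ref{s:measures}. The two evaluations are carried out in \S\ref{s:harmonic} and \S\ref{s:parameters}. Theorems \ref{A} and \ref{B} are proved in \S\ref{s:main}, and Theorem \ref{C} in \S\ref{s:typeA}.

\section{Preliminaries}\label{s:prelim}

\subsection{General notations}
\begin{itemize}
\item $q$ is the order of the residue field, $\zeta=(1-q^{-1})^{-1}$, and $\psi$ is an additive character whose conductor is the ring of integers. An $F$-group and its group of $F$-points are denoted by the same letter.
\item $X(G)$ is the torus of unramified characters of $G$. The maximal compact subgroup of a complex torus $T$ is $T_u$. On a coset of $T_u$, $dt$ is the invariant probability measure.
\item $P=MN$ is a parabolic subgroup with opposite $\bar P=M\bar N$, and $W(M)=N_G(M)/M$. The functors $i_P^G$ and $r_P$ are normalized.
\item $\fa=X^*(M/A_G)\otimes\RR$, $T=X^*(M/A_G)\otimes\CC^\times$, and $r=\dim T$. The element $\chi\otimes z\in T$ defines the character $z^{\operatorname{val}\chi(\cdot)}$ of $M$. A Levi subgroup $L\supset M$ gives $\fa_L\subset\fa$ and $T_L\subset T$ in the same way.
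\item $m$ is the index of $X^*(M/A_G)$ in $X^*(A_M/A_G)$.
\item $\nu\in\fa$ always denotes a point sufficiently deep in the positive chamber of $P$.
\item $\sigma$ is an irreducible unitary supercuspidal representation of $M$, and $\sigma_\lambda=\sigma\otimes q^{-\lambda}$ for $\lambda\in\fa$. Its orbits under $X(M)$ and $X(M)_u$ are $\cO$ and $\cO_u$.
\item Discrete series are unitary. We put $d(\pi)=0$ for all other irreducible $\pi$.
\end{itemize}

\subsection{Parameters and local factors}
Let $\hG^\natural\subset\hG$ and $\hM^\natural\subset\hM$ be the dual groups of $G/A_G$ and $M/A_M$. The representation $\Ad$ in \eqref{eq:HII} is that of ${}^LG$ on $\hg^\natural=\Lie\hG^\natural$. We identify $T$ with the identity component of $Z(\hM)^{\W_F}\cap\hG^\natural$. Then
\begin{equation}\label{eq:m}
\hM\cap\hG^\natural=T\cdot\hM^\natural,\qquad |T\cap\hM^\natural|=m.
\end{equation}
The Killing form $(\cdot,\cdot)$ of $\hg$ is positive definite on $\fa\subset\Lie T$. The orthogonal complement of $\fa_L$ consists of the elements trivial on $A_L$.

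A parameter $\varphi:\W_F\times\SL_2(\CC)\to{}^LG$ is \emph{discrete} if it is bounded on $\W_F$ and $S^\natural_\varphi=Z_{\hG^\natural}(\varphi)$ is finite. Its \emph{triple} $(e,h,f)$ is the image of the standard basis of $\mathfrak{sl}_2$. Its semisimplification $w\mapsto\varphi(w,1)\|w\|^{h/2}$ has the same $\gamma$-factors as $\varphi$. We write $\Fr$ for a geometric Frobenius element and $I$ for the inertia group. For $t\in T$, the twist $\varphi\cdot t$ of a parameter of $M$ is obtained by multiplying $\varphi(\Fr)$ by $t$.

\section{Haar Measures}\label{s:measures}

As in the correction to \cite{HII}, a reductive $F$-group carries the measure defined by $\psi$ and by a generator of the invariant top forms on its split form over $\ZZ$. Thus the maximal compact subgroup of $A_M$ has volume $\zeta^{-\dim A_M}$. We normalize $d\bar n\,dn$ so that $dg=\delta_P(l)\,d\bar n\,dl\,dn$ for $g=\bar nln\in\bar NMN$. This is the measure given by a Chevalley basis.

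For a discrete series $\delta$ of $M$, define $\mu(\delta)$ by $J_{P|\bar P}(\delta)J_{\bar P|P}(\delta)=\mu(\delta)^{-1}$, where the $J$ are the standard intertwining operators. The function $\mu$ is a product of rank one factors $\mu_\alpha$. Each factor is a rational function of one variable and is regular on the unitary axis \cite[V.2]{Wal}. With our measures, the Plancherel formula \cite[VIII.1]{Wal} reads
\begin{equation}\label{eq:planch}
h(1)=\int\tr\pi(h)\,d\pi:=\sum_L\frac1{|W(L)|}\int\tr (i_L^G\delta)(h)\,\mu(\delta)\,d\delta .
\end{equation}
Here $L$ runs over the classes of Levi subgroups and $\delta$ over the discrete series of $L$. The measure $d\delta$ is $d(\delta)$ times the local pullback, by the central character, of the Haar measure giving $X(A_L)_u$ the mass $\zeta^{\dim A_L}$. Only finitely many $X(L)_u$-orbits contribute to a given Bernstein block.

Let $\varphi_\sigma$ be a discrete parameter of $M$. We say that $(\sigma,\varphi_\sigma)$ satisfies \emph{Langlands' formula} in $G$ if
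\begin{equation}\label{eq:L}
\mu(\sigma\otimes t)=\bigl|\gamma\bigl(0,(\hg/\hm)\circ(\varphi_\sigma\cdot t),\psi\bigr)\bigr|\qquad(t\in T_u).\tag{L}
\end{equation}
For $G$ quasi-split and $\sigma$ generic, Shahidi proved this formula with his $\gamma$-factors on the right side \cite[Corollary 3.6]{Sh}; see \cite[Appendix B]{GI} for the measures. So \eqref{eq:L} follows from the assumption in \cite{Wang} that these are the Artin factors.

\section{Tools from Harmonic Analysis}\label{s:harmonic}

This section is unconditional.

\subsection{The Plancherel average of Jacquet modules}
The ring $\cA=\CC[\cO]$ acts on smooth representations of $M$ as a factor of the Bernstein center. Its invariants $\cZ$ under the stabilizer $W(\cO)\subset W(M)$ form the center of the block of $G$ attached to $\cO$.

Choose a compact open subgroup $K$ with an Iwahori factorization for $(P,\bar P)$, such that $\sigma^{K_M}\neq0$, where $K_M=K\cap M$. Let $\cH$ be the summand of $C_c(K\backslash G/K)$ belonging to the block. It is a finite $\cZ$-module. It is torsion free, because an element that kills $i_P^G\sigma'$ for generic $\sigma'\in\cO$ kills every irreducible representation in the block.

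For every smooth $\pi$, the map $\pi^K\to(r_P\pi)^{K_M}$ is surjective and has a section $s$ that is natural in $\pi$. This is Bernstein's form of Jacquet's lemma \cite{Bu}. For $a\in\cA$, the composite
\[
\pi^K\longrightarrow(r_P\pi)^{K_M}\xrightarrow{\ a\ }(r_P\pi)^{K_M}\xrightarrow{\ s\ }\pi^K
\]
is natural in $\pi$, so it is the action of an element $B(a)\in\cH$. The map $B$ is multiplicative and $\cZ$-linear.

A generic $\sigma'\in\cO$ occurs once in $r_Pi_P^G\sigma'$. Let $E(\sigma')$ be the idempotent of $(i_P^G\sigma')^K$ obtained by replacing $a$ above with the projection onto $\sigma'$. We extend it to $i_P^G\sigma'$ by averaging over $K$. Put
\[
D(h)(\sigma')=\tr\bigl(E(\sigma')\,(i_P^G\sigma')(h)\bigr)\qquad(h\in\cH).
\]
Then
\begin{equation}\label{eq:bimodule}
D(B(a)*h)=D(h*B(a))=aD(h).
\end{equation}

\begin{proposition}\label{p:average}
The functions $D(h)$ are rational with a common denominator, and
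\begin{equation}\label{eq:trace}
(B(a)*h)(1)=\int_{\cO_u\otimes q^{-\nu}}a\,D(h)\,\mu\,d\sigma'.
\end{equation}
In particular,
\begin{equation}\label{eq:average}
\int\sum_{\sigma'\in\cO}[r_P\pi:\sigma']\,a(\sigma')\,d\pi=\int_{\cO_u\otimes q^{-\nu}}a\,\mu\,d\sigma'.
\end{equation}
\end{proposition}

\begin{proof}
The functions supported on $\bar PN$ give an embedding $\iota:\sigma'\to r_Pi_{\bar P}^G\sigma'$. If $\mathrm{ev}$ is evaluation at $1$, then $\mathrm{ev}\circ r_P(J_{P|\bar P})\circ\iota$ is the identity. Put
\[
\xi(\sigma')=s\circ\iota\circ\mathrm{ev}:(i_P^G\sigma')^K\to(i^G_{\bar P}\sigma')^K.
\]
The same construction applies to $\sigma\otimes\CC[X(M)]$, so $\xi$ is polynomial in $\sigma'$. By naturality of $s$ we have $E=J_{P|\bar P}\,\xi$. This proves the first assertion, and gives $\mu E=J_{\bar P|P}^{-1}\xi$.

Heiermann \cite[Proposition 2.1]{H1} (see also \cite[2.2]{H2}) proved that, for polynomial $a\xi$, the function
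\[
B'(a)(g)=\int_{\cO_u\otimes q^{-\nu}}\tr\bigl(J_{\bar P|P}(\sigma')^{-1}a(\sigma')\xi(\sigma')\,(i_P^G\sigma')(g^{-1})\bigr)\,d\sigma'
\]
is smooth and compactly supported. The Bernstein center acts under the integral sign. Hence $B'(a)\in\cH$, and $B'$ is $\cZ$-linear.

Choose $z\in\cZ\setminus\{0\}$ such that $z\mu E$ is polynomial and $z$ kills the families in \eqref{eq:planch} with $L$ not conjugate to $M$. This is possible because their infinitesimal characters lie in finitely many proper subvarieties. In $B'(za)$ we may move the contour to $\cO_u$.

On a generic $i_P^G\sigma'$, the element $B(a)$ acts by $\sum_{w\in W(\cO)}a(w\sigma')E(w\sigma')$, where we identify $i_P^Gw\sigma'$ with $i_P^G\sigma'$. So \eqref{eq:planch} gives $B(za)=B'(za)$. Since $\cH$ is torsion free, $B(a)=B'(a)$, and \eqref{eq:trace} follows. To get \eqref{eq:average}, take for $h$ the unit of $\cH$, apply \eqref{eq:planch}, and divide by $\dim\sigma^{K_M}$.
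\end{proof}

\subsection{Isolating the discrete series}

\begin{proposition}\label{p:atom}
Let $\lambda\in\fa$. Let $\theta$ be a character of $T$ with differential $-c(\lambda,\cdot)$ for some $c>0$. There exist $g\in\CC[T]$ with $g(1)\ne0$ and a finite measure $\eta$ on $T_u$ with
\[
\eta(\{1\})=\sum_\pi[r_P\pi:\sigma_\lambda]\,d(\pi),
\]
such that, for every $\Phi\in g\,\CC[T]$ and all sufficiently large integers $\ell$,
\[
m\,\zeta^r d(\sigma)\int_{q^{-\nu}T_u}\Phi(t)\,\theta(t)^\ell\,\mu(\sigma_\lambda\otimes t)\,dt=\int_{T_u}\Phi\,d\eta .
\]
\end{proposition}

\begin{proof}
Consider the finite covering $X(G)\times T\to\cO$, $(\chi,t)\mapsto\sigma_\lambda\otimes\chi t$. Let $a\in\cA$ be the sum of $(\Phi\theta^\ell)(t)$ over the fibers. Let $n$ be the degree of $X(G)\to X(A_G)$; then $X(G)\times T\to X(A_M)$ has degree $mn$. Divide \eqref{eq:average} by $n\zeta^{\dim A_G}$. Its right side becomes the left side of the formula to be proved.

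On the left side of \eqref{eq:average}, the discrete series of $G$ now contribute the finite sum
\[
\sum_{t\in T}\sum_\pi[r_P\pi:\sigma_\lambda\otimes t]\,d(\pi)\,(\Phi\theta^\ell)(t).
\]
We require $g$ to vanish at the points $t\neq1$ that occur.

By the geometric lemma, the other families contribute finitely many integrals
\[
\int_{t_1T_{L,u}}\Phi\,\theta^\ell\,\Psi\,dt,\qquad M\subset L\subsetneq G.
\]
Here $\sigma_\lambda\otimes t_1$ occurs in a Jacquet module of a discrete series $\delta$ of $L$, and $\Psi(t_1t)$ is a constant multiple of $\mu(\delta\otimes t)$. The denominator of $\Psi$ is a product of binomials $1-b\beta$, with $b\in\CC^\times$ and $\beta\in X^*(T)$, which do not vanish on the contour. The central character of $\delta$ is unitary. Hence $|t_1|=q^{\lambda'}$, where $\lambda'$ is the orthogonal projection of $\lambda$ to $\fa_L$. There are three cases.

If $1\notin t_1T_L$, we require $g$ to vanish on $t_1T_L$. The integral is then zero.

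If $1\in t_1T_L$ and $\lambda'=0$, the contour is $T_{L,u}$ and $\theta$ is trivial on it. We obtain the integral of $\Phi$ against a measure without atoms, which we include in $\eta$.

If $1\in t_1T_L$ and $\lambda'\neq0$, we require $g$ to be divisible by the product of the binomials that do not vanish at $1$. The remaining ones have the form $1-\beta$ with $\langle\beta,\lambda'\rangle\ne0$. So the contour $q^{\lambda'}T_{L,u}$ can be moved to $q^{y\lambda'}T_{L,u}$ for any $y\geq1$. There the integrand is $O(q^{Cy-c\ell y(\lambda',\lambda')})$, with $C$ independent of $\ell$. Letting $y\to\infty$ shows that the integral vanishes for large $\ell$.
\end{proof}

\subsection{The $R$-group}
Let $W_\sigma$ be the stabilizer of $\sigma$ in $W(M)$. The roots $\alpha$ with $\mu_\alpha(\sigma)=0$ define a root system, with Weyl group $W^\circ$. We have $W_\sigma=W^\circ\rtimes R$, where $R$ stabilizes the positive system given by $P$. Let $\HH^\circ$ be the graded Hecke algebra of this root system, with polynomial part $\CC[X^*(M)\otimes\CC]$. Its parameters are nonzero, and are chosen so that its reducibility hyperplanes are the real poles of the functions $\mu_\alpha(\sigma_\lambda)$.

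\begin{theorem}[{Solleveld \cite[Theorem B]{So1}}]\label{t:solleveld}
There are a $2$-cocycle $\natural$ of $R$ and an equivalence $\pi\mapsto\VV(\pi)$ between
\begin{itemize}
\item finite length representations of $G$ supported on real unramified twists of $\sigma$, and
\item finite dimensional modules with real weights over $\HH=\HH^\circ\rtimes\CC[R,\natural]$.
\end{itemize}
The equivalences for $M$ and $G$ commute with parabolic induction and with Jacquet restriction.
\end{theorem}

We apply this with the parabolic subgroup for which restriction to the polynomial part corresponds to $r_P$. Thus the generalized $\sigma_\lambda$-part $\cF_\lambda(\pi)$ of $(r_P\pi)^{K_M}$ is naturally $\sigma^{K_M}\otimes\VV(\pi)_\lambda$, where $\VV(\pi)_\lambda$ is the generalized weight space. The completion $\cA_\lambda$ of $\cA$ at $\sigma_\lambda$ acts as the completion of the polynomial part at $\lambda$. Write $\HH=\bigoplus_{v\in R}\HH^\circ v$.

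\begin{proposition}\label{p:R}
The character of $X_\sigma=\sum_\pi d(\pi)[\VV(\pi)]$ vanishes on $\HH^\circ v$ for $v\ne1$. Consequently there are numbers $y_\delta$, indexed by the simple $\HH^\circ$-modules $\delta$, such that
\[
d(\pi)=\sum_\delta y_\delta\,[\VV(\pi)|_{\HH^\circ}:\delta]
\]
for every irreducible $\pi$ in Theorem \ref{t:solleveld}.
\end{proposition}

\begin{proof}
Fix $\lambda\in\fa$, and let $\mathfrak p\subset\cZ$ be the maximal ideal of $\sigma_\lambda$. For $h\in\cH$ put $\tau(h)=\sum d(\pi)\tr\pi(B(1)*h)$, summed over the $\pi$ with infinitesimal character $\mathfrak p$.

We first show that $D(h)=0$ implies $\tau(h)=0$. Push the measure $\tr\pi(B(1)*h)\,d\pi$ forward to the variety of infinitesimal characters. The result has compact support, and it annihilates $\cZ$ by \eqref{eq:trace}. By the Stone--Weierstrass theorem it is zero. Now restrict it to the $X(G)_u$-orbit of $\mathfrak p$. The families with $L\neq G$ have larger dimension and give this orbit measure zero. The discrete series give a continuous density, whose value at $\mathfrak p$ is a positive multiple of $\tau(h)$. So $\tau(h)=0$.

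Completion is exact on finite $\cZ$-modules. Hence the same implication holds for $h$ in the $\mathfrak p$-adic completion $\cH_{\mathfrak p}$.

On finite length representations killed by a power of $\mathfrak p$, the functor $\cF_\lambda$ is a direct summand of $\pi\mapsto\pi^K$. By Yoneda's lemma its natural endomorphisms are therefore elements of $\cH_{\mathfrak p}$. By \eqref{eq:bimodule}, $D$ maps them to the fraction field of $\cA_\lambda$. Each $h\in\HH$ defines such an endomorphism $h^\lambda$, namely its diagonal block on $\VV(\pi)_\lambda$.

Let $h\in\HH^\circ v$ with $v\neq1$. Expanding in intertwining elements, we find a nonzero polynomial $b$ such that
\[
bh=\sum_{w\in W^\circ v}h_w,\qquad h_wa=w(a)h_w\quad\text{for all polynomials }a.
\]
If $w\lambda\neq\lambda$, then $h_w^\lambda=0$. If $w\lambda=\lambda$, then \eqref{eq:bimodule} gives $(a-w(a))D(h_w^\lambda)=0$ for all $a$, so $D(h_w^\lambda)=0$ because $w\ne1$. Hence $D(h^\lambda)=0$, and so $\tau(h^\lambda)=0$. Summing over $\lambda$ proves the first assertion.

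Comparing characters, we get $X_\sigma=|R|^{-1}\Ind_{\HH^\circ}^\HH\Res X_\sigma$. By Clifford theory, $\Ind\delta$ is semisimple and contains a simple module $\VV$ exactly $[\VV|_{\HH^\circ}:\delta]$ times. So we may take for $y_\delta$ the coefficients of $|R|^{-1}\Res X_\sigma$.
\end{proof}

\section{Parameters}\label{s:parameters}

\subsection{Construction of discrete parameters}\label{ss:construction}
Let $\varphi_\sigma$ be a discrete parameter of $M$, with triple $(e_0,h_0,f_0)$ and restriction $\varphi_0$ to $\W_F$. For $\lambda\in\fa$ put
\[
x=\lambda+h_0/2,\qquad\cG=Z_{\hG^\natural}(\varphi_0),\qquad H=Z_\cG(x).
\]
These groups are reductive, and possibly disconnected. Let $\fg_k$ be the $k$-eigenspace of $x$ on $\Lie\cG$. Put $\fh=\fg_0$ and $V=\fg_{-1}$. The group $H$ has finitely many orbits on $V$. Every $f'\in V$ lies in a triple $(e',h',f')$ with $e'\in\fg_1$ and $h'\in\fh$.

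Call $f\in V$ \emph{tempered} if it lies in such a triple with middle element $2x$. Its orbit is then open, so there is at most one tempered orbit. The triple and $\varphi_0$ define a parameter $\varphi_\lambda$ of $G$, and the stabilizer $S$ of $f$ in $H$ is the reductive group $S^\natural_{\varphi_\lambda}$. We call $\lambda$ \emph{discrete} if a tempered $f$ exists and $S$ is finite. In that case $\varphi_\lambda$ is the parameter constructed by Heiermann \cite{H3} and used in \cite{Wang}.

Let $H_M=H\cap\hM$, with Lie algebra $\fh_M$. Let $Q$ be the intersection of $H$ with the parabolic subgroup of $\hG$ opposite to $\widehat P$. Write $V=V_0\oplus V_+\oplus V_-$, where the summands are the intersections of $V$ with $\hm$, $\widehat{\bar{\mathfrak n}}$ and $\hn$ respectively. The orbit $H_Mf_0$ is open in $V_0$. By \eqref{eq:m}, the stabilizer of $f_0$ in $H_M$ is
\[
Z=T\cdot S^\natural_{\varphi_\sigma},\qquad\text{with}\quad[Z:T]=|S^\natural_{\varphi_\sigma}|/m .
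\]
Hence $Y=H_Mf_0+V_+$ is a smooth affine $Q$-stable subvariety of $V$. For tempered $f$ we define
\[
\cP_\lambda=\{hQ\in H/Q:\ \Ad(h^{-1})f\in Y\}.
\]

\subsection{An index computation}
In the rest of this section $\lambda$ is rational. Let $\hg_k$ be the $k$-eigenspace of $x$ on $\hg$. Choose an integer $c>0$ that clears the denominators of the eigenvalues, and put
\[
\theta(h)=\prod_k\det(h\mid\hg_k)^{-ck}\qquad(h\in H).
\]
This character has differential $-c(x,\cdot)$. Since $h_0\perp\fa$, its restriction to $T$ is as in Proposition \ref{p:atom}. It is trivial on $S$, because $\hg_k\simeq\hg_{-k}$ as $S$-modules.

Let $\cR$ be the ring of regular class functions on $H$. It is spanned by characters.

\begin{lemma}\label{l:class}
If $g_0\in\CC[Z]$ and $g_0(1)\neq0$, there is $g\in\cR$ with $g(1)\ne0$ and $g|_Z\in g_0\CC[Z]$.
\end{lemma}

\begin{proof}
The characteristic polynomial in a faithful representation of $H$ defines a finite morphism from $Z$ to the variety of monic polynomials with nonzero constant term. The elements of $Z$ are semisimple, so the fiber through $1$ is $\{1\}$. The image of the zero set of $g_0$ is therefore closed and avoids the image of $1$. So some element of $\cR$ vanishes on that zero set but not at $1$. Take a large power of it.
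\end{proof}

We identify $D$-modules on $V$ with their global sections.

\begin{lemma}\label{l:unstable}
Let $\cN$ be an $H$-equivariant holonomic $D$-module on $V$ whose support contains no tempered element. Let $U$ be a finite dimensional representation of $H$. Then $(U\otimes\theta^\ell\otimes\cN)^H=0$ for large $\ell$.
\end{lemma}

\begin{proof}
Choose an $H$-stable good filtration. Then $\operatorname{gr}\cN$ is a finite $\CC[T^*V]$-module, supported on the conormal bundles of non-tempered orbits. Let $f'$ be non-tempered, with triple $(e',h',f')$, and put $y=x-h'/2\in\fh$. The element $y$ is nonzero, has real eigenvalues, and commutes with the triple. Hence $(h',y)=0$ and $(x,y)=(y,y)>0$.

The conormal space at $f'$ is the centralizer of $f'$ in $\fg_1$. On it $h'$ has eigenvalues $\le0$, so $y$ has eigenvalues $\geq1$. Thus for a conormal vector $v$ at $f'$, the point $\exp(-uy)v$ of $T^*V$ converges as $u\to+\infty$.

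An element $\phi$ of $(\theta^\ell\otimes\CC[T^*V])^H$ satisfies
\[
\phi(\exp(-uy)v)=\exp\bigl(c\ell u(y,y)\bigr)\,\phi(v).
\]
If $\ell>0$, it follows that $\phi(v)=0$. So $\phi$ acts nilpotently on $\operatorname{gr}\cN$. By Hilbert's theorem, $\bigoplus_{\ell\geq0}(U\otimes\theta^\ell\otimes\operatorname{gr}\cN)^H$ is a finite module over the finitely generated ring $\bigoplus_{\ell\ge0}(\theta^\ell\otimes\CC[T^*V])^H$. It therefore vanishes in large degrees.
\end{proof}

For $z\in Z$ and $s\in S$ put
\[
\omega(z)=\frac{\det(1-z\mid\fh/\fh_M)}{\det(1-z^{-1}\mid V/V_0)},\qquad
\Lambda(s)=\sum_i(-1)^i\tr\bigl(s\mid H^i(\cP_\lambda,\CC)\bigr).
\]
Let $Z_c$ and $S_c$ be maximal compact subgroups of $Z$ and $S$, with Haar measures of mass one.

\begin{proposition}\label{p:index}
There are a sign $\epsilon$ and $g\in\cR$ with $g(1)\neq0$ such that, for every $\Phi\in g\cR$ and all sufficiently large $\ell$,
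\[
\int_{q^{-\nu}T_u}\Phi\,\theta^\ell\,\omega\,dt=\epsilon\,\frac{|S^\natural_{\varphi_\sigma}|}{m}\int_{S_c}\Phi\,\Lambda\,ds .
\]
The right side is read as zero if $V$ has no tempered element.
\end{proposition}

\begin{proof}
By Lemma \ref{l:class} we can choose $g$ vanishing on $Z\setminus T$. It then suffices to prove
\begin{equation}\label{eq:index}
\int_{q^{-\nu}Z_c}\Phi\,\theta^\ell\,\omega\,dz=\epsilon\int_{S_c}\Phi\,\Lambda\,ds\qquad(\ell\gg0)
\end{equation}
when $\Phi$ is the character of a representation $U$ of $H$. All signs below are independent of $U$ and $\ell$.

Let $\cN^i$ be the cohomology modules of the $D$-module direct image of the structure sheaf under the action map $H\times_QY\to V$. They are equivariant and holonomic. We compute
\[
I_\ell=\sum_i(-1)^i\dim(U\otimes\theta^\ell\otimes\cN^i)^H
\]
in two ways.

If there is no tempered element, then $I_\ell=0$ for large $\ell$ by Lemma \ref{l:unstable}. Otherwise let $j$ be the inclusion of the affine open orbit $Hf\simeq H/S$. The lemma applies to the kernel and cokernel of $\cN^i\to j_*j^*\cN^i$. Over $Hf$ the action map is the fibration $H\times_S\cP_\lambda\to H/S$. So, up to a shift of degrees, $j^*\cN^i$ is the homogeneous vector bundle with fiber $H^i(\cP_\lambda,\CC)$. As $\theta|_S=1$, for large $\ell$ we get
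\[
\pm I_\ell=\sum_i(-1)^i\dim\bigl(U\otimes H^i(\cP_\lambda,\CC)\bigr)^S=\int_{S_c}\Phi\,\Lambda\,ds.
\]

Next factor the action map through the affine embedding $H\times_QY\to H/Q\times V$. The direct image under this embedding, viewed as a quasi-coherent sheaf on $H/Q$, is induced from the $Q$-module $\cM$ of local cohomology of the structure sheaf of $V$ along $Y$. As an $H_M$-module,
\[
\cM\simeq\CC[H_M/Z]\otimes\operatorname{Sym}(V_+^*)\otimes\operatorname{Sym}(V_-)\otimes\det V_- .
\]
The direct image to $V$ is computed by the de Rham complex along $H/Q$. Its terms are induced from $\bigwedge^i(\fh/\Lie Q)^*\otimes\cM$.

Let $\mathfrak u$ be the nilradical of $\Lie Q$. For an algebraic $Q$-module $\cM'$, the $H$-invariants in the cohomology of the induced sheaf are computed by the complex $(\bigwedge^\bullet\mathfrak u^*\otimes\cM')^{H_M}$. Frobenius reciprocity now gives
\[
\pm I_\ell=\sum_i(-1)^i\dim\Bigl(U\otimes\theta^\ell\otimes{\textstyle\bigwedge^i}(\fh/\fh_M)^*\otimes\operatorname{Sym}(V_+^*\oplus V_-)\otimes\det V_-\Bigr)^Z .
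\]
The element $q^{-\nu}$ is central in $Z$ and contracts $V_+^*\oplus V_-$. So these dimensions are finite, and they can be computed by integrating characters over $q^{-\nu}Z_c$. There the character of $\operatorname{Sym}(V_+^*\oplus V_-)\otimes\det V_-$ converges to $\pm\det(1-z^{-1}\mid V/V_0)^{-1}$. Since $\fh/\fh_M$ is self-dual, we obtain the left side of \eqref{eq:index}.
\end{proof}

\subsection{The adjoint $\gamma$-factors}

\begin{lemma}\label{l:gamma}
Assume \eqref{eq:L}. There are $u_1,u_2\in\cR$ with $u_1(1)=u_2(1)=1$, and a constant $C\ne0$, such that
\[
\mu(\sigma_\lambda\otimes t)=C\,\frac{u_1(t)}{u_2(t)}\,\omega(t)\qquad(t\in T).
\]
If $\lambda$ is discrete, then
$\zeta^r|C|=|\gamma(0,\Ad\circ\varphi_\lambda,\psi)|\big/|\gamma(0,\Ad\circ\varphi_\sigma,\psi)|$.
\end{lemma}

\begin{proof}
We have $\hg/\hm=\hn\oplus\hn^*$. For unitary $t$, the $\gamma$-factors of the two summands at $0$ are complex conjugate, up to a sign independent of $t$. So, up to a constant sign, \eqref{eq:L} holds without the absolute value. It is then an identity of rational functions on $T$.

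Let $\W_F$ act through $w\mapsto\varphi_0(w)\|w\|^x$. For a self-dual representation $U$ of ${}^LM$,
\[
\gamma(s,U,\psi)=\varepsilon(s,U,\psi)\,\frac{\det(1-q^{-s}\Fr\mid U^I)}{\det(1-q^{s-1}\Fr\mid U^I)} .
\]
Let $\gamma^*(U)$ be the value at $s=0$ after deleting the linear factors that vanish there. It is multiplicative in $U$, and equals $\zeta$ for the trivial representation.

Since $\varphi_0$ is bounded, the eigenspaces of $\Fr$ on $(\hg^\natural)^I$ for the eigenvalues $1$ and $q$ are $\fh$ and $V$. Let $u_1,u_2$ be the class functions
\[
\det\bigl(1-h\Fr\mid(\hg^\natural)^I/\fh\bigr),\qquad
\det(h\mid V)\det\bigl(1-q^{-1}h\Fr\mid(\hg^\natural)^I/V\bigr),
\]
divided by their values at $h=1$. Twisting by $t$ does not change the $\varepsilon$-factor of $\hg/\hm$, because opposite weight spaces of $T$ are dual and so have the same conductor. Also, $T$ acts trivially on $\hm$. This proves the first assertion, with $C=\pm\gamma^*(\hg/\hm)$.

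If $\lambda$ is discrete, then $\dim\fh=\dim V$, so $|\gamma^*(\hg^\natural)|=|\gamma(0,\Ad\circ\varphi_\lambda,\psi)|$. In the same way $|\gamma^*(\hm^\natural)|=|\gamma(0,\Ad\circ\varphi_\sigma,\psi)|$. Finally, $\hg^\natural\simeq\hm^\natural\oplus\Lie T\oplus\hg/\hm$.
\end{proof}

\section{The Conjecture and the Main Theorem}\label{s:main}

\subsection{Formal degrees and Euler characteristics}

\begin{theorem}\label{t:euler}
Suppose that $(\sigma,\varphi_\sigma)$ satisfies \eqref{eq:L}, and let $\lambda\in\fa$. Then
\[
\sum_\pi[r_P\pi:\sigma_\lambda]\,\frac{d(\pi)}{d(\sigma)}=
\begin{cases}
|\chi(\cP_\lambda)|\,d(\varphi_\lambda)/d(\varphi_\sigma)&\text{if $\lambda$ is discrete,}\\
0&\text{otherwise.}
\end{cases}
\]
\end{theorem}

\begin{proof}
If $\sigma_\lambda$ supports a discrete series, then it is a pole of $\mu$ of maximal order, so $\{\lambda\}$ is an intersection of polar hyperplanes \cite[Corollaire 8.7]{H2}. By \eqref{eq:L} these hyperplanes are rational. A discrete $\lambda$ is rational as well, because $2x$ has integral eigenvalues. So we may assume that $\lambda$ is rational.

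By Lemma \ref{l:class}, there is one $g\in\cR$ with $g(1)=1$ that serves in both Proposition \ref{p:atom} and Proposition \ref{p:index}. Take a faithful representation $U$ of $H$, and put $\kappa=(1+\tr_U)/(1+\dim U)$. On a compact subgroup of $H$ we have $|\kappa|<1$, except that $\kappa(1)=1$.

Fix $k\geq0$. Apply Proposition \ref{p:atom} to $u_2g\kappa^k$ and Proposition \ref{p:index} to $u_1g\kappa^k$, with the same large $\ell$. By Lemma \ref{l:gamma},
\[
\int_{T_u}u_2\,g\,\kappa^k\,d\eta=\epsilon\,C\,\zeta^r\,d(\sigma)\,|S^\natural_{\varphi_\sigma}|\int_{S_c}u_1\,g\,\kappa^k\,\Lambda\,ds .
\]
Let $k\to\infty$. The left side tends to $\eta(\{1\})\geq0$. The integral on the right tends to $\chi(\cP_\lambda)/|S|$ if $S$ is finite, and to $0$ otherwise. The value of $|C|$ in Lemma \ref{l:gamma} completes the proof.
\end{proof}

\begin{example}
Consider the case of \cite{Wang}, where $P$ is maximal and $\varphi_\sigma$ is trivial on $\SL_2(\CC)$. Let $\chi_0$ be the positive generator of $X^*(M/A_G)$. In the notation of that paper, the discrete point is $\lambda=\tilde\alpha/j=\chi_0/(j\langle\chi_0,\alpha^\vee\rangle)$.

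Here $H=H_M=Z$, so $\cP_\lambda$ is a point and $V$ is a line. The cocharacter $\chi_0:\CC^\times\simeq T$ acts on $V$ with weight $-j\langle\chi_0,\alpha^\vee\rangle$. The stabilizer of a nonzero vector has order $j\langle\chi_0,\alpha^\vee\rangle[Z:T]$. Hence
\[
\frac{|S^\natural_{\varphi_\lambda}|}{|S^\natural_{\varphi_\sigma}|}=j\cdot\frac{\langle\chi_0,\alpha^\vee\rangle}{m}.
\]
This is the identity left open in the main theorem of \cite{Wang}.
\end{example}

\subsection{Generic discrete series}
Suppose that $G$ is quasi-split and that $\varphi_\sigma$ is trivial on $\SL_2(\CC)$. Then $T$ is a maximal torus of $\cG$. The group $W_\varphi=N_\cG(T)/(\cG\cap\hM)$ is the stabilizer in $W(M)$ of the class of $\varphi_\sigma$. We write $W_{\varphi,\lambda}$, $W_{\sigma,\lambda}$, $W^\circ_\lambda$ and $R_\lambda$ for the stabilizers of $\lambda$.

\begin{theorem}\label{t:generic}
In this setting assume \eqref{eq:L}, and let $\pi$ be an irreducible generic subquotient of $i_P^G\sigma_\lambda$. Then $\pi$ is a discrete series if and only if $\lambda$ is discrete. In that case
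\[
\frac{d(\pi)}{d(\sigma)}=\frac{|W_{\varphi,\lambda}|}{|W_{\sigma,\lambda}|}\cdot\frac{d(\varphi_\lambda)}{d(\varphi_\sigma)}.
\]
\end{theorem}

\begin{proof}
We first choose $P$ so that $\lambda$ is dominant and $\pi\subset i_P^G\sigma_\lambda$, following Heiermann and Opdam \cite{HO}. There is some $P'$ with Levi subgroup $M$ such that $\pi\subset i_{P'}^G\sigma_\lambda$. Let $P$ be the parabolic subgroup whose chamber contains $\lambda+\nu'$, for a small $\nu'$ in the chamber of $P'$. Then $J_{P|P'}(\sigma_\lambda)$ is a product of operators induced from rank one operators at strictly negative points.

Each rank one operator is regular and nonzero. Its kernel is zero or is the Langlands quotient of a reducible standard module, and such a quotient is not generic \cite[Theorem 8.1]{Sh}. By Rodier's heredity theorem, the induced kernels have no generic constituent. Hence $\pi$ embeds in $i_P^G\sigma_\lambda$, and $\VV(\pi)_\lambda\neq0$.

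Since $\lambda$ is dominant, $V=V_+$. If $\lambda$ is discrete, it follows that $\cP_\lambda=H/Q$. Counting the fixed points of $T$ gives $\chi(\cP_\lambda)=|W_{\varphi,\lambda}|$. By Theorem \ref{t:euler}, it remains to show that
\begin{equation}\label{eq:dominant}
\sum_{\pi'}[r_P\pi':\sigma_\lambda]\,d(\pi')=|W_{\sigma,\lambda}|\,d(\pi).
\end{equation}

The group $W^\circ_\lambda$ is generated by simple reflections. The corresponding parabolic subalgebra of $\HH^\circ$ has nonzero parameters, so its principal series at $\lambda$ is irreducible by Kato's criterion \cite{KR}. Hence the generalized $\lambda$-weight space of any finite dimensional $\HH^\circ$-module has dimension divisible by $|W^\circ_\lambda|$.

In the principal series of $\HH^\circ$ at $\lambda$, this dimension equals $|W^\circ_\lambda|$. Every simple module with the weight $\lambda$ is a quotient of that principal series. So there is exactly one such module $\delta$, and $\dim\delta_\lambda=|W^\circ_\lambda|$. Since $R$ preserves the dominant chamber, the stabilizer of $\delta$ in $R$ is $R_\lambda$, and $W_{\sigma,\lambda}=W^\circ_\lambda\rtimes R_\lambda$.

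Let $\pi'$ be irreducible with $\VV(\pi')_\lambda\neq0$. By Clifford theory, $\VV(\pi')|_{\HH^\circ}$ is a multiple $n(\pi')$ of the sum of the distinct $R$-conjugates of $\delta$, and
\[
\Ind_{\HH^\circ}^\HH\delta=\bigoplus_{\pi'}\VV(\pi')^{\oplus n(\pi')}.
\]
By Proposition \ref{p:R}, $d(\pi')=n(\pi')\,d_0$ with $d_0$ independent of $\pi'$. So the left side of \eqref{eq:dominant} is
\[
d_0\dim(\Ind\delta)_\lambda=d_0\,|W_{\sigma,\lambda}|.
\]
Finally, $\Ind\delta$ is a quotient of the principal series of $\HH$ at $\lambda$, whose composition factors correspond to those of $i_P^G\sigma_\lambda$. The generic representation $\pi$ occurs there once, by Rodier's theorem. Hence $n(\pi)=1$ and $d_0=d(\pi)$.
\end{proof}

\subsection{The main theorem}\label{ss:main}
Let $G$ be arbitrary, with quasi-split inner form $G^*$. An $F$-pinning of $G^*$ and $\psi$ fix Whittaker data for $G^*$ and its standard Levi subgroups. In this subsection ``generic'' refers to these data.

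We assume that each discrete series $\pi$ of each Levi subgroup of $G$ or $G^*$, including these groups themselves, has a refined parameter $(\varphi_\pi,\rho_\pi)$ with $\varphi_\pi$ discrete, and that the following hold for all these groups.
\begin{enumerate}
\item[(H1)] The map $\pi\mapsto\varphi_\pi$ commutes with conjugation of Levi subgroups. For a Levi subgroup of $G^*$, the packet of each discrete parameter has exactly one generic member, and its $\rho$ is trivial.
\item[(H2)] The map $\pi\mapsto\rho_\pi$ is a bijection from a discrete packet onto the irreducible representations of the component group with the central character prescribed by the inner form. The endoscopic character identities hold.
\item[(H3)] Suppose a discrete series $\pi$ is supported on $\sigma_\lambda$, with $\sigma$ unitary supercuspidal. Then, up to conjugacy, $\varphi_\pi|_{\W_F}=\varphi_\sigma|_{\W_F}$ and the triple of $\varphi_\pi$ has middle element $h_0+2\lambda$. In other words, $\varphi_\pi=\varphi_\lambda$.
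\item[(H4)] For Levi subgroups $M\subset L$ of $G^*$, formula \eqref{eq:L} holds in $L$ for every generic unitary supercuspidal representation of $M$.
\end{enumerate}

The following lemma goes back to Shahidi \cite[\S9]{Sh}. It is our only use of (H2).

\begin{lemma}\label{l:packet}
Let $\pi$ be a discrete series of $G$, and let $\pi^*$ be the generic discrete series of $G^*$ with the same parameter $\varphi$. Then $d(\pi)=\dim\rho_\pi\cdot d(\pi^*)$.
\end{lemma}

\begin{proof}
The conjugacy classes in a strongly regular elliptic stable class form a torsor under a finite abelian group. Let $\Theta_\pi^{\mathrm{st}}$ be the mean of the character $\Theta_\pi$ over these classes.

Let $s$ be an element of the component group that does not come from the center of the dual group. By (H2), the sum $\sum_{\pi'}\tr\rho_{\pi'}(s)\,\Theta_{\pi'}$ over the packet is, on a stable class, a linear combination of transfer factors. These transform by nontrivial characters of the finite group, so the sum has mean zero. By the orthogonality relations, $\Theta^{\mathrm{st}}_\pi$ is therefore $\pm\dim\rho_\pi\,|Z_{\hG}(\varphi)/Z(\hG)^{\W_F}|^{-1}$ times the stable character of $\varphi$. Hence
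\[
\Theta_\pi^{\mathrm{st}}=\pm\dim\rho_\pi\cdot\Theta^{\mathrm{st}}_{\pi^*}
\]
on corresponding elliptic classes.

Evaluate this at $\exp(\varpi^{2n}X)$, where $X$ is regular elliptic, $\varpi$ is a uniformizer and $n$ is large. By the local character expansion, both sides are polynomials in $q^n$. The constant term for a discrete series $\pi$ is $\pm d(\pi)/d(\mathrm{St})$ \cite{Ro}. The Steinberg representations of $G$ and $G^*$ have the same formal degree for our measures \cite[Theorem 1]{Ko}. The lemma follows.
\end{proof}

\begin{theorem}\label{t:main}
Assume \textup{(H1)--(H4)}. Let $\pi$ be a discrete series of a Levi subgroup $L$ of $G$, and put
\[
c(\pi)=\frac{d(\pi)}{\dim\rho_\pi\cdot d(\varphi_\pi)}.
\]
Then $c(\pi)=c(\sigma_0)$ for a generic supercuspidal representation $\sigma_0$ of a Levi subgroup of $G^*$. Up to conjugacy, $\sigma_0$ depends only on the $\hG$-conjugacy class of $\varphi_\pi|_{\W_F}$.

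In particular, \eqref{eq:quotient} holds for every $P$, every unitary supercuspidal $\sigma$, and every discrete series subquotient $\pi$ of $i_P^G\sigma_\lambda$.
\end{theorem}

\begin{proof}
By Lemma \ref{l:packet}, applied to $L$, we may assume that $L\subset G^*$ and that $\pi$ is generic. Let $\varphi_0=\varphi_\pi|_{\W_F}$, and let $(e,h,f)$ be the triple of $\varphi_\pi$.

Choose a maximal torus of $Z_{\widehat L}(\varphi_0)$ whose Lie algebra contains $h$. After conjugation, its centralizer in ${}^LL$ is ${}^LM_0$ for a standard Levi subgroup $M_0$, and $\varphi_0$ is a discrete parameter of $M_0$ \cite[\S3]{Bo}. The point $\lambda=h/2$ is discrete for $(L,M_0,\varphi_0)$, with $\varphi_\lambda=\varphi_\pi$.

Let $\sigma_0$ be the generic member of the packet of $\varphi_0$. It is supercuspidal, for otherwise $\varphi_0$ would factor through a proper Levi subgroup of ${}^LM_0$, by (H3).

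The pair $(M_0,\varphi_0)$ is determined up to the Weyl group by the $\hG$-class of $\varphi_0$, because the maximal tori of $Z_{\hG}(\varphi_0)$ are conjugate. Consider a Weyl group element carrying the simple roots of one standard Levi subgroup to those of another. Its Tits lift preserves the pinnings, and hence genericity. So (H1) shows that $\sigma_0$ is determined up to conjugacy, and also that $W_{\sigma_0}=W_{\varphi_0}$.

By (H4) and Theorem \ref{t:generic}, the generic subquotient $\pi'$ of the representation of $L$ induced from $(\sigma_0)_\lambda$ is a discrete series, and
\[
d(\pi')/d(\varphi_\pi)=d(\sigma_0)/d(\varphi_0).
\]
Its parameter is $\varphi_\pi$ by (H3), so $\pi'=\pi$ by (H1). Thus $c(\pi)=c(\sigma_0)$.

For the last assertion, (H3) gives $\varphi_\pi|_{\W_F}=\varphi_\sigma|_{\W_F}$. Hence $c(\pi)=c(\sigma)$, which is \eqref{eq:quotient}.
\end{proof}

\section{An Application to Levi Subgroups of Type $\mathrm A$}\label{s:typeA}

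This section uses no conjecture. Let $G$ be split, and suppose that all simple factors of $M$ are of type $\mathrm A$. Let $\varphi_\sigma:\W_F\to\hM$ be the Fargues--Scholze parameter of $\sigma$. We use the following properties of these parameters \cite[Theorem I.9.6]{FS}. They are compatible with products, twists, parabolic induction, and homomorphisms that induce isomorphisms of adjoint groups. For supercuspidal representations of $\GL_n$ they are the usual ones.

\begin{proposition}\label{p:typeA}
The representation $\sigma$ is generic for some Whittaker datum, and $\varphi_\sigma$ is discrete. Moreover:
\begin{enumerate}
\item $W_\sigma=W_\varphi$;
\item $d(\sigma)=d(\varphi_\sigma)$;
\item $(\sigma,\varphi_\sigma)$ satisfies \eqref{eq:L}.
\end{enumerate}
\end{proposition}

\begin{proof}
A central extension of $G$ by a split torus does not change $G/A_G$ or any of the assertions. So we may assume that $G_{\mathrm{der}}$ is simply connected. Then $M_{\mathrm{der}}$ is a product of groups $\SL_n$, whose standard representations extend to $M$. Thus $M$ embeds in a group $\tilde M=\prod_i\GL_{n_i}$ with the same derived group.

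By \cite{GK,Tad}, $\sigma$ occurs in the restriction of a unitary supercuspidal representation $\tilde\sigma=\bigotimes\tau_i$ of $\tilde M$. This restriction is multiplicity free. Its constituents are conjugate under $\tilde M$, and exactly one is generic for each Whittaker datum. Their number $k$ is the number of characters of $\tilde M/M$ that fix $\tilde\sigma$. The parameter $\varphi_\sigma$ is the projection of that of $\tilde\sigma$, so it is discrete.

(1) Two lifts of $\varphi_\sigma$ differ by a character of $\tilde M/M$. So $\sigma$ is the only supercuspidal representation with its parameter that is generic for its Whittaker datum. Choose a pinning of $G$ inducing this datum. Every element of $W(M)$ has a lift that preserves the pinning of $M$. This gives (1).

(2) Let $C$ be the kernel of the isogeny $M/A_M\to\tilde M/A_{\tilde M}$, and let $n$ be its order. For our measures the isogeny has Jacobian $|n|_F$. On $F$-points its kernel is $H^0(F,C)$ and its cokernel is $H^1(F,C)$. Schur orthogonality, followed by Tate's Euler characteristic formula and duality, gives
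\[
\frac{d(\sigma)}{d(\tilde\sigma)}=\frac{|n|_F\,|H^1(F,C)|}{k\,|H^0(F,C)|}=\frac{|H^2(F,C)|}{k}=\frac nk .
\]
On the dual side, $|S^\natural_{\varphi_{\tilde\sigma}}|=\prod n_i$. The center of $\hM^\natural$ has order $n^{-1}\prod n_i$, and by Schur's lemma its index in $S^\natural_{\varphi_\sigma}$ is $k$. The two adjoint $\gamma$-factors are equal. So (2) follows from the case of $\GL_n$ \cite[Theorem 3.1]{HII}.

(3) We compare two global functional equations, as Gan and Lomel\'i \cite{GL} do over function fields. Here the Galois side is supplied by potential automorphy. By the product formula for $\mu$, we may assume that $P$ is maximal.

Let $b(\tilde\sigma)=\mu(\sigma)/|\gamma(0,\hn\circ\varphi_\sigma,\psi)|^2$. This is defined on a dense open set of unitary unramified twists of $\tilde\sigma$. It does not change if $\psi$ and the measures are changed together. It does not depend on the constituent $\sigma$, since the constituents are conjugate under the adjoint torus of $G$. Complex conjugation gives $b(\tilde\sigma^\vee)=b(\tilde\sigma)$. By continuity, it suffices to show that $b=1$ on a dense set of twists.

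Choose a CM field $\dot F$ of degree greater than $2$, with a place $v\neq\bar v$ such that $\dot F_v=F$. On a definite unitary group in $n_i$ variables, a Poincar\'e series of small level gives an automorphic representation with any prescribed archimedean component and with an unramified twist of $\tau_i$ at $v$. Its base change $\Pi_i$ to $\GL_{n_i}$ over $\dot F$ \cite[Corollaire 5.3]{La} is regular algebraic and conjugate self-dual. It is cuspidal, being supercuspidal at $v$. We arrange three further properties.
\begin{itemize}
\item The weights of $\hn$ are distinct. We choose the archimedean components so that these weights take distinct values on the infinitesimal character of $\Pi=\bigotimes\Pi_i$ at every complex embedding.
\item We twist the $\Pi_i$ by characters $\xi/\xi^c$, with $\xi$ of finite order, unramified at $v$ and trivial at $\bar v$. In this way $\Pi_v$ runs through a dense set of unitary unramified twists of $\tilde\sigma$.
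\item We make a solvable CM base change, of degree $d$ and split completely at $v$, after which $\Pi$ has Iwahori-fixed vectors at all finite places not above $v$ or $\bar v$.
\end{itemize}

Each $\Pi_i$ has a pure, totally odd, polarized compatible system of Galois representations \cite[Theorem 2.1.1]{BLGGT}. Apply an irreducible constituent $r_j$ of $\hn$ to these systems. As $r_j$ is a tensor product of Schur functors and powers of determinants, the result is pure and inherits a symmetric polarization. It is regular by our choice of weights. By Patrikis and Taylor \cite[Corollary 2.2]{PT}, a pure, regular, totally odd, polarized weakly compatible system over a CM field is strictly compatible, and its completed $L$-function is meromorphic and satisfies the expected functional equation.

Restricting cusp forms from $\tilde M$ to $M$ yields a globally generic cuspidal representation whose local components occur in those of $\Pi$. Shahidi's functional equation for $r_j$ \cite[Theorem 3.5]{Sh} involves the same partial $L$-function, up to the usual shift of $s$. By the same theorem, his local factors are the Artin factors at the archimedean places and at places with Iwahori-fixed vectors.

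Divide the two functional equations, multiply over $j$, and take the square of the absolute value at $s=0$. Only the places above $v$ and $\bar v$ remain. By \cite[Corollary 3.6]{Sh} we obtain $b(\Pi_v)^d\,b(\Pi_v^\vee)^d=1$. Hence $b(\Pi_v)=1$.
\end{proof}

Together with Theorem \ref{t:generic}, this already proves \eqref{eq:HII} for the generic discrete series supported on $M$. To treat the others we recall their refined parameters.

Let $\cQ$ be the intersection of $\cG$ with the parabolic subgroup opposite to $\widehat P$. For a discrete parameter $\varphi$ of $G$ with $\varphi|_{\W_F}=\varphi_\sigma$ and triple $(e,h,f)$, put
\[
\cB_\varphi=\{g\cQ\in\cG/\cQ:\ \Ad(g^{-1})h,\ \Ad(g^{-1})f\in\Lie\cQ\}.
\]
The group $\overline S_\varphi=Z_{\hG}(\varphi)/Z(\hG)$ acts on this variety. Let $\cB_\varphi^\lambda$ be the open and closed part where $\Ad(g^{-1})h$ projects to $2\lambda\in\Lie T$. A semisimple element of $\Lie\cQ$ is conjugate to its projection under the unipotent radical of $\cQ$. Hence $\cB^\lambda_\varphi\simeq\cP_\lambda$ if $\lambda$ is discrete and $\varphi_\lambda$ is conjugate to $\varphi$, and $\cB^\lambda_\varphi$ is empty otherwise.

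Let $\HH_\cG^\circ$ be the graded Hecke algebra of the roots $\beta$ of $(\cG^\circ,T)$, with reducibility hyperplanes $\beta=\pm1$. Let $\HH_\cG$ be its untwisted crossed product with the stabilizer of the positive roots in $W_\varphi$. The following results are due to Lusztig \cite{Lu} for connected $\cG$. In general they are in \cite[\S\S3--4]{AMS} and \cite[\S3]{So2}, applied to the constant local system.
\begin{enumerate}
\item[(a)] $\cB_\varphi$ has no odd homology. The space $H_*(\cB_\varphi)$ is an $\HH_\cG$-module induced from $\HH^\circ_\cG$, and its generalized $\lambda$-weight space is $H_*(\cB_\varphi^\lambda)$.
\item[(b)] This action commutes with $\overline S_\varphi$. For $\varphi$ discrete and $\rho$ irreducible, the nonzero modules $\Hom_{\overline S_\varphi}(\rho,H_*(\cB_\varphi))$ are simple. They are non-isomorphic for non-conjugate pairs $(\varphi,\rho)$.
\end{enumerate}

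\begin{theorem}\label{t:typeA}
There is an isomorphism $\HH\simeq\HH_\cG\otimes\CC[X^*(G)\otimes\CC]$ that is the identity on polynomials. The relation
\[
\VV(\pi)\simeq\Hom_{\overline S_{\varphi_\pi}}\bigl(\rho_\pi,H_*(\cB_{\varphi_\pi})\bigr)
\]
defines a bijection between
\begin{itemize}
\item the discrete series $\pi$ of $G$ supported on some $\sigma_\lambda$ with $\lambda\in\fa$, and
\item the classes of pairs $(\varphi,\rho)$ with $\varphi$ discrete, $\varphi|_{\W_F}=\varphi_\sigma$, and $\rho$ an irreducible representation of $\overline S_\varphi$ occurring in $H_*(\cB_\varphi)$.
\end{itemize}
The semisimplification of $\varphi_\pi$ is the Fargues--Scholze parameter of $\pi$, and
\[
d(\pi)=\frac{\dim\rho_\pi}{|S^\natural_{\varphi_\pi}|}\,|\gamma(0,\Ad\circ\varphi_\pi,\psi)| .
\]
\end{theorem}

\begin{proof}
By \eqref{eq:L}, the function $\mu(\sigma_\lambda)$ on $\fa$ has the same zeros and poles as $\prod_\beta\beta(\lambda)/(1+\beta(\lambda))$, where $\beta$ runs over the roots of $\cG^\circ$. So the two algebras have the same root hyperplanes and the same reducibility hyperplanes. This identifies their parts indexed by $W^\circ$; the signs of the parameters can be adjusted by changing the signs of simple reflections. The groups $R$ agree by Proposition \ref{p:typeA}(1).

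To see that $\natural$ is trivial, take $\lambda=0$ in the proof of Theorem \ref{t:generic}. There $\delta$ is the principal series of $\HH^\circ$ at $0$, and it extends to $\HH$ because $n(\pi)=1$ for a generic constituent $\pi$. It also extends to the untwisted crossed product, since $R$ fixes $0$. By Schur's lemma $\natural$ is a coboundary. This gives the isomorphism.

We claim that
\[
X_\sigma=\sum_\varphi d(\varphi)\,[H_*(\cB_\varphi)],
\]
where $\varphi$ runs over the classes of discrete parameters extending $\varphi_\sigma$. Both characters vanish on $\HH^\circ v$ for $v\neq1$, by Proposition \ref{p:R} and (a). Both sides have the same weight multiplicities, by Theorem \ref{t:euler}, Proposition \ref{p:typeA} and (a). The weight multiplicity functions of the simple $\HH^\circ$-modules are linearly independent \cite[Theorem 5.5]{EM}, \cite[Theorem 4.4.2]{BC}. So the two characters also agree on $\HH^\circ$, which proves the claim.

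By (b), the right side contains the simple module attached to $(\varphi,\rho)$ with coefficient $\dim\rho\cdot d(\varphi)>0$, and contains no other simple module. Comparing coefficients gives the bijection and the formula. Finally, if $\lambda$ is a weight of $\VV(\pi)$, then $\varphi_\pi=\varphi_\lambda$ by (a). Its semisimplification is $\varphi_\sigma\cdot q^{-\lambda}$, which is the Fargues--Scholze parameter of $\pi$.
\end{proof}

\end{document}
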